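\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem*{conj*}{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\brac}[1]{\left(#1\right)}
\newcommand{\scalar}[1]{\left\langle #1 \right\rangle}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Eps}{\mathcal{E}}

\begin{document}

\title{Generalized Dual Sudakov Minoration via Extremal Subsets - A Short Proof}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof of the Generalized Regular Dual Sudakov estimates of Mendelson, Milman and Paouris for ellipsoids and cubes. The argument works for every origin-symmetric convex body $K$, and so it also proves the conjecture at which their Program was aimed: for every origin-symmetric log-concave probability measure $\mu$ on $\Real^n$,
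\[
M\Big(Z_p(\mu) , 128 \int \norm{x}_K d\mu \cdot K\Big) \leq \exp(29 p) \;\;\; \forall p \geq 1 .
\]
Here $Z_p(\mu)$ is the $L_p$-centroid body and $M$ is the packing number. The proof maximizes a Brunn--Minkowski ratio over pairs of convex subsets, and tests the maximizer against hyperplane cuts. It relies only on the Pr\'ekopa--Leindler inequality and the Blaschke selection theorem.
\end{abstract}

\section{Introduction}

Let $K \subset \Real^n$ be an origin-symmetric convex body, with norm $\norm{\cdot}_K$. For compact $A,B \subset \Real^n$, the packing number $M(A,B)$ is the largest number of pairwise disjoint translates $x_i + B$ with $x_i \in A$. Throughout, $C$ is a universal positive constant which may differ between formulas. The dual Sudakov Minoration of Pajor and Tomczak-Jaegermann \cite{PT} states that if $G$ is a standard Gaussian vector and $B_2^n$ is the Euclidean unit ball, then
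\[
M(B_2^n , t K) \leq \exp\big(C (\E \norm{G}_K)^2 / t^2\big) \;\;\; \forall t > 0 .
\]

Now let $\mu$ be an origin-symmetric log-concave probability measure on $\Real^n$. The role of the ball is taken by the centroid bodies $Z_p(\mu)$, $p \geq 1$, whose support functions are
\[
h_{Z_p(\mu)}(\theta) = \brac{\int \abs{\scalar{x,\theta}}^p d\mu(x)}^{1/p} .
\]
The size of $K$ is measured either by $I_1(\mu,K) := \int \norm{x}_K d\mu$, or by the quantile $m_1(\mu,K)$, for which $\mu(m_1(\mu,K) K) = 1/e$. Markov's inequality gives $m_1 \leq 2 I_1$. Mendelson, Milman and Paouris \cite{MMP} studied the following statement, which is the dual form of a conjecture made independently by them and by Lata{\l}a \cite{Lat14}.

\begin{conj*}[Generalized Dual Sudakov Minoration]
For all $\mu$ and $K$ as above,
\[
M(Z_p(\mu) , C I_1(\mu,K) K) \leq \exp(Cp) \;\;\; \forall p \geq 1 .
\]
\end{conj*}

They reduced it to a three-part Program based on dimension reduction, and carried that Program out in two cases \cite[Theorems 7.4 and 10.4]{MMP}.

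\begin{thm*}[Mendelson--Milman--Paouris]
Let $\mu$ be as above, $p \geq 1$ and $t > 0$.
\begin{enumerate}
\item For every origin-symmetric ellipsoid $\Eps$,
\begin{equation} \label{eq:ell}
M(Z_p(\mu) , t\, m_1(\mu,\Eps) \Eps) \leq \exp\brac{C \brac{\frac{p}{t^2} + \frac{p}{t}}} .
\end{equation}
\item For the cube $B_\infty^n = [-1,1]^n$,
\begin{equation} \label{eq:cube}
M(Z_p(\mu) , t\, C \log\log(e+n)\, m_1(\mu,B_\infty^n) B_\infty^n) \leq \exp\brac{C \log(e+n) \brac{\frac{p}{t^2} + \frac{p}{t}}} .
\end{equation}
\end{enumerate}
\end{thm*}

Their proof of (\ref{eq:ell}) combines a small-ball Johnson--Lindenstrauss lemma, Paouris' volume bound for $Z_p(\mu)$, inequalities for quermassintegrals and K.~Ball's bodies. Their proof of (\ref{eq:cube}) uses (\ref{eq:ell}) together with the Rudelson--Vershynin theorem on combinatorial dimension. We know of no other proof of these estimates in this generality, and of no earlier proof of the Conjecture. Related results include the following.
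\begin{itemize}
\item Giannopoulos, Paouris and Valettas \cite{GPV} proved (\ref{eq:ell}) for isotropic $\mu$ and $\Eps = B_2^n$.
\item Lata{\l}a proved the primal form of the Conjecture for product measures \cite{Lat97} and for several classes of invariant measures \cite{Lat14}. Bednorz, Martynek and Meller \cite{BMM} have recently proposed a proof of the primal form for unconditional measures.
\item H.~Zhang \cite{Zhang} recently proved Lata{\l}a's conjecture on weak and strong moments of log-concave vectors, by an argument using mutual information.
\end{itemize}

\subsection{The Argument}

Talagrand's proof of the Gaussian inequality \cite[Section 3.3]{LT} bounds the measure of a translate of $K$ from below, and then counts disjoint translates. We do the same, with the Gaussian shift formula replaced by an inequality valid for all log-concave measures. It is stated in terms of Tukey's half-space depth
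\[
d_\mu(x) := \inf \set{\mu(H) \; ; \; H \text{ is a closed half-space containing } x} .
\]
There are three parts.
\begin{enumerate}
\item \textbf{Part 1.} Any two convex bodies of large measure have subsets $A$ and $B$ of large measure, such that $A$ is at most $16$ times as wide as $B$ in every direction.
\item \textbf{Part 2.} Applying this to a half-space and to $K$ gives the shift inequality
\[
\mu(x + 32 K) \geq d_\mu(x)^5 \mu(K)^{20} \;\;\; \forall x \in \Real^n .
\]
\item \textbf{Part 3.} Points of $\frac12 Z_p(\mu)$ have depth at least $\frac12 e^{-p}$, so only $e^{Cp}$ of the corresponding translates can be disjoint. Smaller scales are reached by averaging independent samples.
\end{enumerate}

Several of the ideas have precedents. Passing to subsets which extremize a sumset ratio is the device of Petridis \cite{Pet}, and a penalized extremal pair drives the proof of Marton's conjecture by Gowers, Green, Manners and Tao \cite{GGMT}. The closest antecedent of the summation in Part 1 is \cite[Proposition 2.2]{Zhang}, where log-concavity is used to compare increments at shifted information budgets and the comparisons are then added up. Here extremality allows us to do this with quantiles of a single linear functional. The averaging in Part 3 is a form of Maurey's empirical method \cite{Pis}. No result of these papers, or of \cite{MMP}, is used in the proofs.

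\subsection{Results}

Let $\tau(K)$ be the least constant such that
\[
\E \Big\Vert \sum_{j=1}^k \eps_j x_j \Big\Vert_K \leq \tau(K) \sqrt{k} \;\;\; \forall k \geq 1 \;\; \forall x_1,\ldots,x_k \in K ,
\]
where the $\eps_j$ are independent random signs. It is invariant under invertible linear maps, and lies between $1$ and the type-2 constant of $\norm{\cdot}_K$.

\begin{thm}[Generalized Regular Dual Sudakov] \label{thm:main}
Let $\mu$ be an origin-symmetric log-concave probability measure on $\Real^n$, let $K \subset \Real^n$ be an origin-symmetric convex body, and let $p \geq 1$. Then
\[
M(Z_p(\mu) , t\, m_1(\mu,K) K) \leq
\begin{cases}
\exp(C p / t) & t \geq 64 , \\
\exp(C \tau(K)^2 p / t^2) & 0 < t \leq 64 .
\end{cases}
\]
At $t = 64$ the left-hand side is at most $e^{29 p}$. In particular, the Conjecture is true.
\end{thm}

\begin{cor}[Ellipsoids, Cubes and Polytopes] \label{cor:main}
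The estimate (\ref{eq:ell}) holds. Moreover, if $K$ is an origin-symmetric polytope with $2N$ facets, then for $\mu$ and $p$ as above,
\begin{equation} \label{eq:poly}
M(Z_p(\mu) , t\, m_1(\mu,K) K) \leq \exp\brac{C \brac{\log(e+N) \frac{p}{t^2} + \frac{p}{t}}} \;\;\; \forall t > 0 .
\end{equation}
\end{cor}

The estimate (\ref{eq:poly}) implies (\ref{eq:cube}) and its extension to polytopes \cite[Corollary 10.5]{MMP}. It removes the iterated logarithm, as well as the logarithm in front of $p/t$. We check in Section \ref{sec:conclude} that the remaining logarithm is needed.

\section{Notation} \label{sec:notation}

A convex body is a compact convex set with non-empty interior. Its support function is $h_A(\theta) = \max_{x \in A} \scalar{x,\theta}$, and its width in the direction $\theta$ is $h_{A-A}(\theta) = h_A(\theta) + h_A(-\theta)$. As in \cite{MMP}, a probability measure is log-concave if it has a density $e^{-V}$ with $V : \Real^n \to \Real \cup \set{+\infty}$ convex. Its support is then a closed convex set, and hyperplanes have measure zero. We use two classical facts.

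\medskip
\noindent\textbf{Pr\'ekopa--Leindler} (see \cite{Gar}). If $\mu$ is log-concave, then for closed convex sets $A,B$ and $\lambda \in (0,1)$,
\begin{equation} \label{eq:PL}
\mu(\lambda A + (1-\lambda) B) \geq \mu(A)^\lambda \mu(B)^{1-\lambda} .
\end{equation}
Moreover, convolutions and dilates of log-concave measures are log-concave.

\medskip
\noindent\textbf{Blaschke selection} (see \cite[Section 1.8]{Sch}). The non-empty compact convex subsets of a given convex body form a compact space in the Hausdorff metric.

\medskip
Minkowski combinations are continuous in this metric. So is $A \mapsto \mu(A)$: if $A_j \to A$, then $1_{A_j} \to 1_A$ pointwise outside the null set $\partial A$.

\section{Part 1 - An Extremal Pair of Subsets} \label{sec:part1}

No symmetry of $\mu$ is assumed in this section or the next.

\begin{prop} \label{prop:pair}
Let $\mu$ be a log-concave probability measure on $\Real^n$, and let $A_0,B_0$ be convex bodies of positive measure. Then there are convex bodies $A \subset A_0$ and $B \subset B_0$ with
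\[
A - A \subset 16 (B - B) \quad \text{and} \quad \mu(A) \mu(B)^4 \geq \mu(A_0)^5 \mu(B_0)^{20} .
\]
\end{prop}

\begin{proof}
After intersecting $A_0$ and $B_0$ with the support of $\mu$, we may assume that every convex body contained in either of them has positive measure.

\medskip
\noindent\textbf{Step 1 (choice of the pair).} For convex bodies $A \subset A_0$ and $B \subset B_0$, put
\[
A \oplus B := \tfrac15 A + \tfrac45 B , \qquad Q(A,B) := \frac{\mu(A)^{1/4} \mu(B)}{\mu(A \oplus B)} .
\]
Let $\delta := \mu(A_0)^5 \mu(B_0)^{20}$. By (\ref{eq:PL}) and by $\mu(A_0 \oplus B_0) \leq 1$, respectively,
\[
Q(A,B)^{20} \leq \mu(A) \mu(B)^4 \quad \text{and} \quad Q(A_0,B_0)^{20} \geq \delta .
\]
So in maximizing $Q$ we may restrict to pairs with $\mu(A) \mu(B)^4 \geq \delta$. These form a compact set on which $Q$ is continuous. Fix a maximizing pair $(A,B)$. It satisfies the asserted bound on the measures. By maximality, all convex bodies $A' \subset A$ and $B' \subset B$ satisfy
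\begin{equation} \label{eq:extremal}
\frac{\mu(A' \oplus B')}{\mu(A \oplus B)} \geq \brac{\frac{\mu(A')}{\mu(A)}}^{1/4} \frac{\mu(B')}{\mu(B)} .
\end{equation}

\medskip
\noindent\textbf{Step 2 (cutting by hyperplanes).} Fix $\theta \neq 0$. The function
\[
s \mapsto \mu\set{x \in A \; ; \; \scalar{x,\theta} \geq s} / \mu(A)
\]
decreases continuously and strictly from $1$ to $0$ on $[-h_A(-\theta) , h_A(\theta)]$. Let $a$ be its inverse, defined on $[0,1]$. Thus $a(0) - a(1)$ is the width of $A$ in the direction $\theta$. Define $b$ in the same way from $B$.

Given $0 < \eps \leq 1/2$, consider the four convex bodies
\begin{align*}
A_+ &:= \set{x \in A \; ; \; \scalar{x,\theta} \geq a(\eps^2)} , & B_+ &:= \set{x \in B \; ; \; \scalar{x,\theta} \geq b(\sqrt{\eps})} , \\
A_- &:= \set{x \in A \; ; \; \scalar{x,\theta} \leq a(\eps)} , & B_- &:= \set{x \in B \; ; \; \scalar{x,\theta} \leq b(\eps^2)} .
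\end{align*}
By (\ref{eq:extremal}),
\[
\frac{\mu(A_+ \oplus B_+)}{\mu(A \oplus B)} \geq (\eps^2)^{1/4} \sqrt{\eps} = \eps , \qquad
\frac{\mu(A_- \oplus B_-)}{\mu(A \oplus B)} \geq (1-\eps)^{1/4} (1-\eps^2) > 1 - \eps .
\]
The last inequality holds because $(1-\eps)(1+\eps)^4 \geq (1-\eps)(1+4\eps) > 1$. Both $A_+ \oplus B_+$ and $A_- \oplus B_-$ lie in $A \oplus B$, so they have a common point $z$. For this point,
\[
a(\eps^2) + 4 b(\sqrt{\eps}) \leq 5 \scalar{z,\theta} \leq a(\eps) + 4 b(\eps^2) ,
\]
and therefore
\begin{equation} \label{eq:increment}
a(\eps^2) - a(\eps) \leq 4 \big( b(\eps^2) - b(\sqrt{\eps}) \big) .
\end{equation}

\medskip
\noindent\textbf{Step 3 (summation).} Add up (\ref{eq:increment}) over $\eps = 2^{-2^k}$, $k = 0,1,2,\ldots$. Both sides telescope, and we get
\[
a(0) - a(1/2) \leq 4 \big( 2 b(0) - b(1/2) - b(1/\sqrt{2}) \big) \leq 8 h_{B-B}(\theta) .
\]
The same inequality for $-\theta$ reads $a(1/2) - a(1) \leq 8 h_{B-B}(\theta)$. Hence $h_{A-A}(\theta) \leq 16 h_{B-B}(\theta)$. The pair $(A,B)$ was chosen independently of $\theta$, so $A - A \subset 16 (B-B)$.
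\end{proof}

\section{Part 2 - From Half-Spaces to Translates} \label{sec:part2}

\begin{thm}[Shift Inequality] \label{thm:shift}
Let $\mu$ be a log-concave probability measure on $\Real^n$, and let $K$ be an origin-symmetric convex body. Then
\[
\mu(x + 32 K) \geq d_\mu(x)^5 \mu(K)^{20} \;\;\; \forall x \in \Real^n .
\]
Consequently, if $\mu(K) > 0$ and $d_\mu \geq \alpha > 0$ on a compact set $Z$, then
\begin{equation} \label{eq:count}
M(Z , 32 K) \leq \alpha^{-5} \mu(K)^{-20} .
\end{equation}
\end{thm}

\begin{proof}
Suppose that $\mu(x + 32K) < \gamma < d_\mu(x)^5 \mu(K)^{20}$ for some $x$ and $\gamma$. The set
\[
L := \set{y \in \Real^n \; ; \; \mu(y + 32 K) \geq \gamma}
\]
is closed, is convex by (\ref{eq:PL}), and does not contain $x$. Choose a closed half-space $H \ni x$ disjoint from $L$. Since $\mu(H) \geq d_\mu(x)$, the intersection $A_0$ of $H$ with a large enough ball satisfies $\mu(A_0)^5 \mu(K)^{20} > \gamma$.

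Proposition \ref{prop:pair} with $B_0 = K$ gives $A \subset H$ with $\mu(A) > \gamma$ and $A - A \subset 32 K$. Any $y \in A$ satisfies $A \subset y + 32K$, and so belongs to $L \cap H$. This is a contradiction.

Finally, (\ref{eq:count}) holds because the measures of disjoint translates add up to at most $1$.
\end{proof}

\section{Part 3 - Packing the Centroid Bodies} \label{sec:part3}

From now on $\mu$ is origin-symmetric, $p \geq 1$, and $Z_p = Z_p(\mu)$.

\subsection{Depth of Centroid Bodies}

The next lemma is well known up to constants (cf. \cite[Section 4.2]{BGP}). We include its one-dimensional proof.

\begin{lem} \label{lem:depth}
If $x \in Z_p$ and $s \geq 1$, then $d_\mu(x/(2s)) \geq \frac12 e^{-p/s}$.
\end{lem}

\begin{proof}
Let $X$ have law $\mu$, fix $\theta \neq 0$, and put $S := \scalar{X,\theta}$. For $u \geq 0$ let
\[
\psi(u) := -\log \P(\abs{S} \geq u) = -\log \big(2 \P(S \geq u)\big) .
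\]
Then $\psi(0) = 0$, and $\psi$ is convex by (\ref{eq:PL}). Since $S$ has no atoms, there is $r > 0$ with $\psi(r) = p$. By convexity, $\psi(ur) \geq up$ for $u \geq 1$, and $\psi(ur) \leq up$ for $u \leq 1$. Using the first of these bounds and $u \leq e^{u-1}$,
\[
\E \abs{S/r}^p \leq 1 + \int_1^\infty p u^{p-1} e^{-pu} du \leq 1 + p e^{-p} \leq 2 .
\]
Thus $\scalar{x,\theta} \leq h_{Z_p}(\theta) \leq 2r$. The second bound now gives
\[
\P\big(S \geq \scalar{x/(2s),\theta}\big) \geq \P(S \geq r/s) \geq \tfrac12 e^{-p/s} .
\]
As $\theta$ was arbitrary, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Rescale $K$ so that $m_1(\mu,K) = 1$, that is, $\mu(K) = 1/e$.

\medskip
\noindent\textbf{Large scales.} Let $t = 64 s$ with $s \geq 1$. By Lemma \ref{lem:depth} and (\ref{eq:count}),
\[
M(Z_p , tK) = M\big(Z_p/(2s) , 32 K\big) \leq 2^5 e^{5p/s} e^{20} .
\]
If $s \leq p$, this is at most $e^{29 p/s}$, as required. The case $s = 1$, together with $m_1 \leq 2 I_1$, proves the Conjecture.

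If $s > p$, the packing number equals $1$. Indeed, a point $y \notin K$ lies in a closed half-space $H$ which misses $K$. The sets $H$, $-H$ and $K$ are then disjoint, so
\[
d_\mu(y) \leq \tfrac12 (1 - 1/e) < \tfrac12 e^{-1/3} .
\]
Lemma \ref{lem:depth}, with $3p$ in place of $s$, therefore shows that $Z_p \subset 6pK \subset tK$. So all the translates $x + tK$, $x \in Z_p$, contain the origin.

\medskip
\noindent\textbf{Small scales.} Let $0 < t \leq 64$, $\tau := \tau(K)$ and $k := \lceil (128 \tau/t)^2 \rceil$. Let $X_1,\ldots,X_k$ be independent with law $\mu$. Their average $\bar X$ has a log-concave law $\nu$, to which we will apply (\ref{eq:count}).

A half-space which contains every $X_j$ contains $\bar X$. Hence, by Lemma \ref{lem:depth},
\[
d_\nu \geq d_\mu^k \geq (2 e^p)^{-k} \quad \text{on } Z_p/2 .
\]
The event that every $X_j$ lies in $K$ has probability $e^{-k}$. Conditionally on it, the $X_j$ are still independent and symmetric, so multiplying them by independent random signs does not change their joint law. The conditional mean of $\Vert \bar X \Vert_K$ is thus at most $\tau/\sqrt{k} \leq t/128$. By Markov's inequality,
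\[
\nu\big( \tfrac{t}{64} K \big) \geq \tfrac12 e^{-k} .
\]
Now (\ref{eq:count}), applied to $\nu$ and $\frac{t}{64} K$, gives
\[
M(Z_p , tK) = M\big(Z_p/2 , \tfrac{t}{2} K\big) \leq (2 e^p)^{5k} (2 e^k)^{20} \leq e^{43 k p} .
\]
Since $k \leq 2 (128 \tau/t)^2$, the proof is complete. \qed

\subsection{Proof of Corollary \ref{cor:main}}

If $\Eps$ is an ellipsoid and $x_1,\ldots,x_k \in \Eps$, then $\E \Vert \sum_j \eps_j x_j \Vert_\Eps^2 = \sum_j \norm{x_j}_\Eps^2 \leq k$. So $\tau(\Eps) = 1$, and Theorem \ref{thm:main} gives (\ref{eq:ell}).

If $K$ has $2N$ facets, then $\norm{\cdot}_K$ is the maximum of $2N$ linear functionals, each bounded by $1$ in absolute value on $K$. For $x_1,\ldots,x_k \in K$ and $\lambda > 0$, Jensen's inequality gives
\[
\exp\Big( \lambda \E \Big\Vert \sum_j \eps_j x_j \Big\Vert_K \Big) \leq 2N (\cosh \lambda)^k \leq 2N e^{k \lambda^2/2} .
\]
Taking $\lambda = \sqrt{2 \log(2N)/k}$ yields $\tau(K)^2 \leq 2 \log(2N)$, and Theorem \ref{thm:main} gives (\ref{eq:poly}). To deduce (\ref{eq:cube}), take $N = n$ and note that $4 \log\log(e+n) \geq 1$. \qed

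\section{Concluding Remarks} \label{sec:conclude}

\subsection{Sharpness}

The estimate (\ref{eq:ell}) is best possible for $p \in [1,n]$ and $t \geq \sqrt{p/n}$, as shown in \cite[Section 11.1]{MMP}.

For general bodies, the two ranges of $t$ in Theorem \ref{thm:main} do behave differently. Let $\mu$ be uniform on $B_\infty^n$, so that $m_1(\mu,B_\infty^n) \leq 1$. By Jensen's inequality $h_{Z_1}(\theta) \geq \abs{\theta_i}/2$, so $Z_1$ contains the points $e_1/2,\ldots,e_n/2$. Hence
\[
M\big(Z_1(\mu) , \tfrac15 m_1(\mu,B_\infty^n) B_\infty^n\big) \geq n .
\]
Thus no dimension-free bound holds at $t = 1/5$, and there the logarithm in (\ref{eq:poly}) is of the right order for $p = 1$.

\subsection{The Program and the Primal Conjecture}

Theorem \ref{thm:main} gives the conclusion of the Program \cite[Theorem 1.3]{MMP} unconditionally, with $R = 64$ in the notation there. In particular, it replaces the dimension-dependent form of the Conjecture, which was derived in \cite{MMP} from the boundedness of isotropic constants. We have not reproved the intermediate estimates of the Program, some of which also cover non-convex star bodies and smaller scales. Nor does our argument produce a dimension-reducing map.

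The primal conjecture asks for the corresponding bound with the two bodies replaced by their polars and interchanged. It is not proved here. It would follow from Pietsch's duality conjecture for entropy numbers, but counterexamples to the latter have recently been announced \cite{OAI}.

\end{document}
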